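# Discriminant Complements and the Common Kernel of Their Linear Representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi_{d,n}$ be the fundamental group of the space of smooth hypersurfaces of degree $d$ and dimension $n$. Carlson and Toledo proved that the kernel of its monodromy representation contains a free group of rank two, and they asked whether $\Phi_{d,n}$ is linear or residually finite. We show that, for all but finitely many $(d,n)$ with $d\ge3$ and $n\ge2$, one free group of rank two lies in the kernel of *every* linear representation and of every homomorphism to a finite group. So both questions have negative answers for these $(d,n)$.

## 1. Introduction

The forms of degree $d$ which define smooth hypersurfaces in $\mathbb P^{n+1}$ make up the complement $\widetilde U$ of the discriminant in a vector space. Let $U$ be its projectivization, and write
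$$\Phi=\Phi_{d,n}=\pi_1(U),\qquad \widetilde\Phi=\pi_1(\widetilde U).$$
The group $\Phi$ acts on the primitive cohomology of a hypersurface. Let $K$ be the kernel of this action. A group is called *large* if it has a homomorphism with Zariski-dense image to a noncompact semisimple real algebraic group. Such a group contains a free group of rank two. Our starting point is the main result of [CT].

**1.1. Theorem (Carlson–Toledo).** *The group $K$ is large if $d>2$ and $(d,n)\ne(3,0),(3,1)$.*

Later work replaced the action on cohomology by the monodromy in the mapping class group. Its kernel was studied for plane quartics by Kuno [Ku] and Harris [Har], for plane curves of every degree $d\ge4$ by Salter [Sa], and in higher dimensions by Hain [Ha]. Lönne [Lö] found a presentation of $\Phi$.

The proofs in [CT] and [Sa] detect the kernel by a second linear representation, which comes from cyclic branched covers. This leaves open the possibility that some further representation is faithful. In [CT, §9] it is asked whether $\Phi$ is linear or residually finite, and it is conjectured that in general $\Phi$ is neither linear nor a lattice in a Lie group. The statement on lattices is proved for cubic surfaces in [ACT]. We know of no earlier case in which $\Phi$ has been shown to be nonlinear.

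Write $\operatorname{Res}(B)$ for the intersection of the subgroups of finite index in a group $B$. Homomorphisms carry $\operatorname{Res}$ into $\operatorname{Res}$. If $B$ is finitely generated, then by Malcev's theorem every finite-dimensional representation of $B$, over any field, is trivial on $\operatorname{Res}(B)$.

**1.2. Theorem.** *For all but finitely many pairs $(d,n)$ with $d\ge3$ and $n\ge2$, the group $\operatorname{Res}(\Phi_{d,n})$ contains a free group of rank two. This free group lies in the kernel of every finite-dimensional linear representation of $\Phi_{d,n}$.*

**1.3. Corollary.** *For these $(d,n)$ the group $\Phi_{d,n}$ is not residually finite and is not linear over any field. It does not embed in any Lie group with finitely many components.*

For the last assertion, note that the kernel of the adjoint representation of such a Lie group is virtually abelian.

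Some exceptions to linearity statements are to be expected in low degree and dimension; for instance, the spherical braid groups $\Phi_{d,0}$ are linear. Our proof does not give an explicit list of the excluded pairs, and it says nothing about plane curves.

Several ingredients come from elsewhere. The tuples of curves in §5, and the correspondence between elementary transformations and Hurwitz moves, are those of the mirror construction of Hacking and Keating [HK1]. Our action of line bundles and automorphisms is modelled on the symplectomorphisms of [HK2]. Realizing a factorization by polynomial approximation goes back to Rudolph [Ru]. Our task is to make these symmetries hold in the fundamental group of a discriminant complement and to draw the consequence for its finite quotients. The mechanism differs from that of Toledo's non-residually finite projective groups [To], which rests on central extensions of arithmetic groups.

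## 2. Outline of the proof

We write ${}^xy=xyx^{-1}$, and we say that $x$ and $y$ *braid* if $xyx=yxy$. Suppose that an abelian group $P$ acts on a group $H$ by automorphisms $X_L$, and put $x_L=X_L(x)$. Given $t\in H$, define
$$s(L)=t\,t_L\,t^{-1}.$$

**2.1. Criterion.** *Let $H$ be a subgroup of $B$. Let $P$ be a lattice with an integral symmetric form, acting on $H$ through conjugations by elements of $B$. Let $\Gamma$ be a group of isometries of $P$, and let $E,E^*\in P$ satisfy $E^2=-1$ and $E\cdot E^*=0$. Assume the following.*

1. *For each $\phi\in\Gamma$, some automorphism of $H$ takes $t_L$ to $t_{\phi L}$ for all $L$.*
2. *The element $s(E)$ is fixed by $E^\perp$, and $X_E$ acts on $s(E^*)$ as conjugation by $s(E)$.*
3. *For each $N>0$ there is $\phi\in\Gamma$ with $\phi E\equiv E^*$ modulo $NP$.*

*Then $[s(E),s(E^*)]\in\operatorname{Res}(B)$.*

**Proof:** In a finite quotient of $B$, the group $P$ acts on the image of $H$ through some $P/NP$. Choose $\phi$ as in (3), so that $s(\phi E)$ and $s(E^*)$ have the same image. By (1) and (2), $s(\phi E)$ is fixed by $(\phi E)^\perp$. This sublattice contains $E+(E\cdot\phi E)\phi E$, which is congruent to $E$ modulo $NP$. So $X_E$ fixes the image of $s(E^*)$, and (2) finishes the proof. ∎

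We apply this with $B$ the fundamental group of a space of smooth affine surfaces, and $P$ the Picard group of an auxiliary rational surface $Y$. The group $\Gamma$ consists of automorphisms of $Y$. The class $E$ is that of an irreducible exceptional curve, while $E^*$ is that of a reducible one. No automorphism takes $E$ to $E^*$, but strong approximation provides automorphisms which do so modulo every $N$.

In §§3–4 we attach a tuple of meridians in $B$ to every tuple of curves on a marked torus. In §5 we use this to construct $H$ and verify (1) and (2). Condition (3) is proved in §6. In §7 we map $B$ to $\widetilde\Phi$. It remains to show that the commutator survives there. No linear representation can show this, so in §8 we use Floer homology.

## 3. Pencils and their meridians

Let $G_0$ be a form with an isolated critical point. We write $B(G_0)$ for the fundamental group of the space of polynomials with leading form $G_0$ and smooth zero locus. It is finitely presented.

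A *vanishing path* starts at the base point, ends transversally at a smooth point of the discriminant, and otherwise avoids the discriminant. We take it up to homotopy through such paths. It determines a meridian, denoted by the same letter, and the group acts on vanishing paths by $q\mapsto{}^xq$. The braid group acts on tuples of paths, or of group elements, by the *Hurwitz moves* $(x,y)\mapsto({}^xy,x)$. Tuples are considered up to simultaneous conjugation.

Give the variables $x,y,w$ positive integer weights. A *pencil* is a pair of polynomials $(F,g)$ whose parts $F_0,g_0$ of highest weight define surfaces meeting transversally outside the origin. Its members are the curves $F=0,\ g=c$.

A *configuration* is a pencil together with a tree of disjoint arcs in the $c$-plane, issuing from a common base point. We require the members over the tree to be smooth, except that over each endpoint there is one node, at a smooth point of the surface $F=0$. Nothing is required away from the tree. A nearby pencil has a nearby tree.

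**Insertion.** Let $a,b$ be the weights of $F_0,g_0$. Let $F_\lambda=\lambda^aF(\lambda^{-1}\,\cdot)$ and $g_\lambda=\lambda^bg(\lambda^{-1}\,\cdot)$ be the weighted rescalings. Call a pair $(F^+,g^+)$ *admissible* if:

- both polynomials vanish at the origin to order greater than $\max(a,b)$;
- for some second system of weights, the pairs $(F_\lambda+F^+,g_\lambda+g^+)$ are pencils with highest parts independent of $\lambda$;
- the curve $F_0+F^+=g_0+g^+=0$ is smooth outside the origin.

**3.1. Lemma.** *If $c$ stays bounded and $\lambda\to0$, the singular points of the member of $(F_\lambda+F^+,g_\lambda+g^+)$ at level $\lambda^bc$ have weighted norm $O(\lambda)$. After rescaling, this pair converges to $(F,g)$. Thus a configuration for $(F,g)$ gives one for the new pair, uniformly on compact families.*

**Proof:** By admissibility the singular points tend to the origin. Let $\rho$ be the weighted norm of one of them. If $\rho/\lambda$ were unbounded, rescaling by $\rho$ would give in the limit a singular point of $F_0=g_0=0$ of norm one. The remaining assertions follow. ∎

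The same proof applies to other numbers of equations and variables. It also shows that admissibility is an open condition, even when $F_0,g_0$ vary. Two successive insertions amount to a single one, up to a diagonal change of coordinates. The two scales may be taken to zero in either order, because the second insertion only adds small terms of high order.

For each $m$, fix ternary forms $F_m,g_{2m}$ of degrees $m,2m$ which define smooth plane curves meeting transversally. For large $m$, Bertini's theorem shows that a general pair $(F^+,g^+)$ with these leading forms and the required order of vanishing is admissible. The bad choices lie in a proper algebraic subset. So a path of configurations lifts to a path of inserted configurations, with prescribed ends.

**Doubling.** The next lemma is the classical degeneration of a surface to a double cover.

**3.2. Lemma.** *Let $(F,g)$ have leading forms $F_m,g_{2m}$, and suppose that $Z=\{F=0\}$ is smooth. For large $R$, the polynomial*
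$$G=g+RF^2$$
*has a leading form $G_0$ with an isolated critical point. As $R\to\infty$, its critical points with bounded critical value converge to those of $g|_Z$, and near $Z$ it converges to $g|_Z+\zeta^2$, where $\zeta=\sqrt R\,F$. This is uniform on compact families.*

**Proof:** The projective surfaces $G=c$ converge to twice the closure of $Z$. Near a point of this closure, take the equation of $Z$ as one coordinate. The equation of the surface becomes $(g-c)|_Z+\zeta^2+O(R^{-1/2})=0$, with $g-c$ homogenized. The transversality of the leading forms excludes singular points near infinity, on the surface and on its section at infinity. ∎

Given a configuration, insert it as above, perturb $F$ slightly to make $Z$ smooth, and double. The polynomials $G-c$, with $c$ in the arcs, form vanishing paths. We call the resulting tuple in $B(G_0)$ the *meridians* of the configuration. A statement holds *stably* if it holds once $m$, and then $R$, are sufficiently large. Finitely many stable statements hold in a common group $B(G_0)$.

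**3.3. Lemma.** *The meridians are stably unchanged by a deformation of the configuration. Suppose that a configuration with two arcs degenerates, the tree shrinking to a point, to a member having just two nodes, or just one cusp, at smooth points of $F=0$. Then the two meridians commute, or braid, respectively.*

**Proof:** A lifted path can be perturbed to avoid the locus where $Z$ is singular, which has complex codimension one. This gives the first assertion. For the second, adding affine-linear functions to $g$ unfolds the limiting singularities versally. Versality survives the small perturbations of Lemmas 3.1 and 3.2. So the meridians are the standard generators for the complement of a normal crossing, or of a cuspidal curve. ∎

**Suspension.** Fix a squarefree binary form $\varphi_0$, and let $\mathcal S$ be the affine space of polynomials $\varphi(x,y)$ with this leading form. A polynomial map $u:\mathbb C\to\mathcal S$ defines a pencil
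$$F=u(w)(x,y),\qquad g=w$$
for the weights $(N,N,1)$, where $N>\deg u$. From now on “stably” includes the choice of a large $N$, made before that of $m$. A tree makes this pencil a configuration exactly when $u$ maps its arcs to vanishing paths.

**3.4. Proposition.** *Every tuple of vanishing paths in $\mathcal S$ arises in this way. The meridians of the configuration, which we call the* suspension *of the tuple, depend stably only on the tuple up to conjugation. Suspension commutes with Hurwitz moves and with deletion of entries.*

**Proof:** Represent the tuple by a continuous map from a tree to $\mathcal S$ which is holomorphic on small discs about the endpoints. By Mergelyan's theorem it can be approximated by a polynomial map on the union of the tree and the discs.

Two representatives of conjugate tuples are homotopic through such maps, with an isotopy of the tree. Approximate at finitely many closely spaced times and interpolate linearly. This gives a path of configurations of bounded degree, and Lemma 3.3 applies. Hurwitz moves and deletions only change the tree. ∎

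Call a pair of vanishing paths *nodal* or *cuspidal* if it is conjugate to the standard pair near a curve $\varphi$ with two nodes, or with one cusp. The suspension of a nodal pair commutes, and that of a cuspidal pair braids. To see this, apply Lemma 3.3 to $(\varphi+\varepsilon\ell-w,\ w)$, with $\ell$ a general linear form and $\varepsilon\to0$.

## 4. Curves on a torus

Let $\mathcal M$ be the pure mapping class group of a torus with $r\ge4$ marked points. A *curve* will mean an isotopy class of nonseparating simple closed curves, and we identify it with its Dehn twist.

**4.1. Theorem.** *To each tuple of curves one can stably attach a tuple of meridians in $B(G_0)$, its* suspension, *with the following properties.*

1. *Suspension commutes with Hurwitz moves and deletions, and is unchanged by the action of $\mathcal M$.*
2. *Two curves which meet once give meridians which braid.*
3. *Two disjoint, nonisotopic curves give meridians which commute.*
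4. *Two equal curves give the meridians of $(\varphi+w^2-\tau^2,\ w)$ with tree $[-\tau,\tau]$, where $\varphi\in\mathcal S$ has one node and $\tau$ is small.*

Fix parallel curves $a_1,\dots,a_r$, with one marked point between each two consecutive ones, and a curve $b$ crossing each of them once. For $i,j,k$ in cyclic order put
$$\xi=a_ia_k,\qquad \Delta=(b\xi)^2,\qquad z=a_jb\xi ba_j .$$
Then $\Delta$ and $\Delta z$ are the fundamental elements of Artin groups of types $A_3$ and $D_4$. Both $\Delta$ and $z$ commute with $b$ and interchange $a_i$ with $a_k$.

Let $\partial',\partial'',\tilde\partial$ be the twists around the groups of marked points between $a_i$ and $a_j$, between $a_j$ and $a_k$, and between $a_k$ and $a_i$. Let $\partial$ be the twist around the first two groups together. The chain and star relations [LP, Propositions 2.9 and 2.12] say that $\Delta^2=\partial\tilde\partial$ and $\Delta z=\partial'\partial''\tilde\partial$. Since $\xi\Delta z=\Delta a_j\Delta a_j$, it follows that
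$$({}^\Delta a_j)\,\partial=a_ia_j^{-1}a_k\,\partial'\partial''. \tag{4.1}$$
The curves ${}^{\Delta^{\pm1}}a_j$ lie between $a_i$ and $a_k$. They are the images of $a_j$ under half twists which exchange the two groups of points.

Let $\mathcal G$ be the central extension of $\mathcal M$ obtained by replacing one marked point by a boundary circle. By [LP, §3.1], $\mathcal G$ is generated by $b,a_1,\dots,a_r$, subject to these relations: the $a_i$ commute, each $a_i$ braids with $b$, and
$$[a_l,\ {}^{\Delta^{-1}}a_j]=1\qquad(i,j,k,l\text{ in cyclic order}).\tag{4.2}$$
Conjugation by $a_l\xi b$ turns (4.2) into
$$[\,{}^{a_ia_k}b,\ {}^{a_ja_l}b\,]=1.\tag{4.3}$$
The *degree* is the homomorphism $\mathcal G\to\mathbb Z$ sending each generator to $1$. The kernel of $\mathcal G\to\mathcal M$ is generated by the boundary twist, which has degree $12$.

We first realize these relations by vanishing paths, the last one only after suspension.

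**4.2. Lemma.** *For a suitable $\varphi_0$ there are vanishing paths $b$, $a_i$, $h_i$ $(1\le i\le r)$ in $\mathcal S$ such that:*

*(i) the pairs $(a_i,b)$ and $(h_i,a_i)$ are cuspidal, while $(h_i,b)$, $(a_i,a_j)$ and $(h_i,a_j)$ are nodal for $i\ne j$;*

*(ii) for $i,j,k,l$ in cyclic order, the suspension of $({}^{a_ia_k}b,\ {}^{a_ja_l}b)$ commutes.*

**Proof:** *Construction.* Put $p=x^2+y^2$. Let $\psi(x,y)$ range over the polynomials of some degree $\nu>r$ with a fixed leading form prime to $p$. Insert the pairs $(p-\delta,\psi)$ as in Lemma 3.1, now in two variables. Replace the resulting pair $(\alpha,\beta)$ by the curve $\alpha^2=\epsilon\beta$, with $\epsilon>0$ small. These curves have a common squarefree leading form $\varphi_0$. As in Lemma 3.2, on a compact set of parameters such a curve can be singular only in two places: near a multiple zero of $\psi$ on the conic $p=\delta$, and near the origin when $\delta$ is near zero.

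For $\delta\ne0$ the conic is a cylinder, on which $\psi$ is a Laurent polynomial with fixed extreme coefficients. Its $2\nu$ zeros can move freely, provided that their product is fixed. An arc joining two zeros gives a vanishing path. Disjoint arcs give a nodal pair, and arcs sharing only an endpoint give a cuspidal pair.

Now keep $\psi(0)>0$ and take $\delta>0$ small. There are then $\nu$ zeros on each side of the real circle, which we call the waist. Decreasing $\delta$ to about $\sqrt{\epsilon\psi(0)}$ produces a node near the origin, and so defines a vanishing path $b$. This degeneration can be followed while the zeros on either side move or collide. Hence $b$ forms a nodal pair with each arc which misses the waist. It is also fixed by every braid on one side with total winding number zero about the cylinder.

Let the $a_i$ be disjoint arcs, each crossing the waist once, numbered in cyclic order. Let $h_i$ join an endpoint of $a_i$ to an unused zero, missing the waist and the other arcs. This gives (i), except for the pairs $(a_i,b)$.

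*Reduction to quartics.* The braids which fix $b$ carry any four disjoint arcs crossing the waist once to any other four, since an unused zero can correct the winding number. So it suffices to treat one set of four. Take $\psi$ to be $\rho-x^2y^2$ plus terms of higher order, with $\rho$ and $\delta$ small. Eight zeros then lie near the origin, joined in pairs by four radial arcs. The estimates of Lemma 3.1 are uniform as this picture shrinks. So our five paths are inserted from the family
$$\varphi_{w,c}=\eta p^2-p+x^2y^2+2wxy+c,\qquad \eta=1/\epsilon .$$
Its discriminant consists of four curves:

- $c=0$, where there is a node at the origin;
- $(w\mp1)^2=(1+4\eta)c$, where there are two nodes on the line $x=\pm y$;
- $c=w^2+1/(4\eta)$.

The first three bound a real triangle, with vertices $(\pm1,0)$ and $(0,1/(1+4\eta))$. The fourth misses this triangle and the half-plane $c\le0$. The base point lies in the triangle, and the five paths are real. The path $b$ runs to the bottom side, $a_1$ and $a_3$ to the right side, and $a_2$ and $a_4$ to the left side.

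At $(1,0)$ the curve has an $A_3$ singularity. Up to a square and positive constants, the family is there $u^4+(w-1)u^2+c$. Over the triangle this has four real roots, and $a_1,b,a_3$ are the three consecutive segments. So $(a_1,b)$ and $(a_3,b)$ are cuspidal. The vertex $(-1,0)$ treats $a_2$ and $a_4$, which completes (i).

*The extra relation.* Pass from the triangle to $c<0$ by a half turn about $c=0$. Then move to $w>1$, and let $c$ increase to $0$. In the local model the two inner roots turn through a right angle, and the two outer roots then collide between them. This vanishing path is ${}^{(a_1a_3)^{\pm1}}b$. Moving instead to $w<-1$ gives ${}^{(a_2a_4)^{\pm1}}b$, with the same sign. For either sign the pair is conjugate, up to order, to the one in (ii).

The parabola $c=w^2-4$ follows these two paths. By transitivity of insertion, the suspension in (ii) is therefore the pair of meridians of
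$$F=\eta p^2-p+(xy+w)^2-4,\qquad g=w,$$
with weights $(1,1,2)$ and tree $[-2,2]$.

We now deform $g$. Put $v=xy+w$ and $g_s=sv-xy$ for $0\le s\le1$, so that $g_1=w$. The highest parts $\eta p^2+v^2$ and $sv-xy$ are transversal outside the origin for all these $s$. On the smooth surface $F=0$, the function $g_s$ has two nondegenerate critical points on $x=y=0$, with values $\pm2s$. Its other critical points lie on $x=\pm y$, and their values are
$$\pm\frac1{4\eta}\pm\sqrt{\Big(4+\frac1{4\eta}\Big)\Big(s^2+\frac1{4\eta}\Big)} .$$
By the Cauchy–Schwarz inequality, which is strict because $s\neq2$, these exceed $2s$ in absolute value. So $(F,g_s)$ with the tree $[-2s,2s]$ is a configuration for $s>0$. At $s=0$ it degenerates to a curve with two nodes, and Lemma 3.3 gives (ii). ∎

**Proof of Theorem 4.1:** Call two vanishing paths *interchangeable* if substituting one for the other, in any tuple, stably leaves the suspension unchanged. The group $B(\varphi_0)$ acts on the set $\mathcal V$ of equivalence classes.

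Consider inserting an extra entry $q$ just before an entry $p$, making one Hurwitz move, and deleting $q$. This operation gives two facts.

- If $q$ and $q'$ are interchangeable, so are ${}^qp$ and ${}^{q'}p$. Thus $q$ and $q'$ act in the same way on $\mathcal V$.
- If the suspension of $(q,p)$ commutes, then ${}^qp$ is interchangeable with $p$. Thus $q$ and $p$ commute on $\mathcal V$.

By Lemma 4.2 and (4.3), the group $\mathcal G$ acts on $\mathcal V$. We must show that the stabilizer $S\subset\mathcal G$ of the class $b$ contains the stabilizer of the curve $b$. We use that the members of a nodal pair fix each other, and that a cuspidal pair of paths satisfies ${}^{ab}a=b$ and ${}^{ba}b=a$.

Take $(i,j,k)=(j-1,j,j+1)$ in the definitions of $\Delta$ and $z$. Both fix the class $b$. For $z$ this is immediate. For $\Delta=\xi b\xi b$ it follows from ${}^{b\xi}b={}^{a_i^{-1}b}a_k$. Consider
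$$\sigma_j=\Delta^{-1}h_jzh_j=\xi^{-1}h_j\,({}^{\Delta^{-1}}a_j)\,a_jh_j .$$
The first expression shows that $\sigma_j$ fixes the class $b$ and commutes with $b,a_i,a_k$. It also shows that $\sigma_j$ conjugates $a_j$ to ${}^{\Delta^{-1}}a_j$, because the braid relations imply that $h_jzh_j$ commutes with $a_j$. The second expression, with (4.2), shows that on $\mathcal V$ it commutes with the other $a_l$. So $\sigma_j$ realizes on $\mathcal V$ a half twist exchanging the two marked points next to $a_j$. Hence $S$ is invariant under these half twists, which act on $\mathcal G\subset\mathcal M\times\mathbb Z$ and preserve the degree.

The group $S$ contains the following elements:

- $b$;
- $(a_1b)^3$, which reverses the curve $b$;
- ${}^{a_1b}a_2$, a curve parallel to $b$ with one marked point between them;
- $\Delta z^{-1}$, which has degree zero and maps to the twist around two adjacent marked points.

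The last two, with their conjugates under the braid group of the annulus complementary to $b$, generate the pure braids of that annulus, up to powers of $b$. So $S$ maps onto the stabilizer of $b$ in $\mathcal M$. Finally, the twist around all the marked points has two lifts in $S$. One is $(a_1b)^6$, of degree $12$. The other is a product of conjugates of $\Delta z^{-1}$, of degree $0$. So $S$ contains the kernel of $\mathcal G\to\mathcal M$.

Thus each curve $\gamma(b)$ determines a class $\gamma\cdot b\in\mathcal V$, which acts as the twist about that curve. This assignment is equivariant for $\mathcal M$ and for the half twists. Suspend these classes. Then (1) and (4) follow from Proposition 3.4. Under the full mapping class group, a pair of curves as in (2) is equivalent to $(a_1,b)$, and a pair as in (3) to some $(a_i,a_j)$. So (2) and (3) follow from Lemma 4.2(i). ∎

## 5. The action of the Picard group

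A *seed* is a finite list of primitive vectors in $\mathbb Z^2$. Take a smooth projective toric surface whose fan contains these vectors. For each vector, blow up the point $-1$ of the corresponding boundary curve. If a vector is repeated, blow up repeatedly along the proper transform of that curve. We get a surface $Y$ with an anticanonical cycle $D=D_1+\dots+D_r$. Put $P=\operatorname{Pic}(Y)$.

If the fan contains $\pm v$, there is a toric ruling $f_v$ with the corresponding boundary curves as sections. If $v$ is in the seed and has exceptional class $E_v$, we may contract $f_v-E_v$ in place of $E_v$. This *mutation* gives a second description of $Y$, in which
$$v\mapsto-v,\qquad u\mapsto u+\max(0,v\wedge u)\,v\quad\text{for the other vectors }u. \tag{5.1}$$
The second formula also describes the effect on the rays of the fan. The canonical coordinates on the boundary curves are preserved; see [GHK]. We shall use only finitely many mutations, and we take the fan fine enough for all of them.

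A *marking* of $Y$ is a sequence of blow-downs $Y=Y_\ell\to\dots\to Y_0$ to a Hirzebruch surface, taking $D$ to the toric boundary. It includes the ruling $f$ of $Y_0$ and a class $\sigma$ on $Y_0$ with $\sigma\cdot f=1$. We use only markings obtained from toric descriptions of $Y$. So each centre is a corner of the boundary or the point $-1$ of a boundary curve. Write $E_j$ for the total transforms of the exceptional curves, $P_j\subset P$ for $\operatorname{Pic}(Y_j)$, and $K_j$ for the canonical class of $Y_j$. There are four *moves*.

1. Interchange two consecutive blow-ups whose centres are distinct points.
2. If the first centre lies on a section in the boundary, replace $E_1$ by $f-E_1$ and $\sigma$ by $\sigma-E_1$.
3. If $Y_0=\mathbb P^1\times\mathbb P^1$ and $\sigma^2=0$, interchange $f$ and $\sigma$.
4. Replace $\sigma$ by $\sigma\pm f$.

Moves 1 and 2 at corners connect the Hirzebruch fans containing a given pair $\pm v$. Move 3 replaces $v$ by a vector $v'$ with $v\wedge v'=\pm1$. A mutation is move 2 at a smooth point of the boundary. Hence finitely many markings which come from seeds related by mutations are connected by moves, once the fan is fine enough.

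Let $P$ act on a group $H$, and let $t\in H$. With $s_j=s(E_j)$ as in §2, the *tuple* of a marking is
$$(s_\ell,\dots,s_1,\ t_0,\ t_f,\ t_\sigma,\ t_{\sigma+f}).$$
Let $c_j$ be the product of its last $j+4$ entries. Call the marking *good* if:

- (a) $t_0t_f$ is fixed by $f$, and ${}^{c_0}t=t_{K_0}$;
- (b) for $j\ge1$, $s_j$ braids with $t$ and is fixed by $P_{j-1}$;
- (c) for $j\ge0$, $c_j$ is fixed by $P_j$.

For a good marking, (b) and induction give
$${}^{s_j}t_L=t_{L+E_j}\quad(L\in P_{j-1}),\qquad {}^{c_j}t_L=t_{L+K_j}\quad(L\in P_j).\tag{5.2}$$
Thus $X_{K_j}$ acts on the tuple as the full twist of the last $j+4$ entries. By (a), $X_f$ makes one Hurwitz move in each of the two final pairs. The automorphism $X_\sigma$ moves the first of these pairs past the second, and then makes a number of Hurwitz moves in it which is determined by $\sigma^2$. So *each $X_L$ acts on the tuple by a braid which depends only on $\sigma^2$ and the coordinates of $L$.*

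**5.1. Lemma.** *A move takes a good marking to a good marking with a Hurwitz equivalent tuple, provided that the two interchanged entries commute in the case of moves 1 and 3.*

**Proof:** Move 4 is clear from (a).

*Move 1.* Let $s=s_j$ and $s'=s_{j+1}$ commute. By (5.2), $X_{E_{j+1}}$ acts on $s$ as conjugation by $s'$, so it fixes $s$. Then $s'c_{j-1}=s^{-1}c_{j+1}$ is fixed by $P_{j-1}$ and by $E_{j+1}$. This proves (b) and (c) for the new order.

*Move 3.* Here $K_0=-2f-2\sigma$. Conjugation by $t_\sigma t_{\sigma+f}$ takes $t_{\sigma+2f}$ to $t_\sigma$, and $t_f$ commutes with $t_\sigma$. Hence
$$t_{-\sigma}={}^{c_0}t_{\sigma+2f}={}^{t_0}t_\sigma .$$
So $t_0t_\sigma$ is fixed by $\sigma$. The $c_j$ are unchanged.

*Move 2.* Write $E=E_1$, $s=s_1$, $E'=f-E$, $\sigma'=\sigma-E$ and $s'=s(E')$. Put $\kappa=t_0t_f$ and $\theta=s\kappa$. Both $\kappa$ and $\theta$ are fixed by $f$. By (b),
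$$\theta=t_0t_Et_f=t_Et_ft_{f+E},\qquad\text{so}\qquad \theta_{-E}=t_{-E}t_0t_{E'}=t_0t_{E'}t_f=s'\kappa. \tag{5.3}$$
In particular $s'$ is fixed by $f$. Conjugating the braiding pair $(s,t_{-f})$ by $t_0^{-1}$ gives $(t_E,t_f)$. So $t_0$ braids with $t_{E'}$, and hence with $s'$. It follows that $s'\kappa=\kappa_{-E}s'$.

Now $c_1=\theta\kappa_\sigma=\kappa_E\theta_\sigma$, and $c_1$ is fixed by $E$. Translating the first expression by $-E$ and the second by $-2E$ gives
$$c_1=s'\kappa\kappa_{\sigma'}=\kappa_{-E}\,s'\,\kappa_{\sigma'},\qquad c_1=\kappa_{-E}\,s'_{\sigma'}\,\kappa_{\sigma'}.$$
So $s'$ is fixed by $\sigma'$. Therefore $c_0'=\kappa\kappa_{\sigma'}=s'^{-1}c_1$ is fixed by $f$ and $\sigma'$. Also $c_0'$ conjugates $t$ to ${}^{s'^{-1}}t_{K_1}=t_{K_1-E'}$. The new marking is thus good.

Finally, the last five entries of the old tuple are Hurwitz equivalent to $(t_0,t_E,t_f,t_\sigma,t_{\sigma+f})$. Apply the braid $X_{-E}$ and then use (5.3). This gives $(t_0,t_{E'},t_f,t_{\sigma'},t_{\sigma'+f})$, which is equivalent to the last five entries of the new tuple. ∎

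Match the components $D_i$ with the curves $a_i$ of §4, in cyclic order. Let $L\in P$ act on $\mathcal M$ as conjugation by $a^L=\prod a_i^{L\cdot D_i}$, and take $t=b$. Every marking then has a tuple of curves.

**5.2. Lemma.** *A marking with $Y_0=\mathbb P^1\times\mathbb P^1$ and $\sigma^2=0$ is good for $\mathcal M$. For any marking, the two curves interchanged in move 1 or move 3 are disjoint and nonisotopic.*

**Proof:** If a centre is a smooth point of $D_i$, then $a^E=a_i$ and $s(E)=a_i$. If it is the corner of $D_i$ and $D_k$, creating $D_j$, then $a^E=a_ia_j^{-1}a_k$ and $s(E)={}^\Delta a_j$. This curve lies between $a_i$ and $a_k$, meets $b$ once, and separates the marked points between $a_i$ and $a_k$ into two nonempty groups. This proves (b).

It also proves the assertion about move 1, since two distinct smooth points of one component never occur as centres. The assertion about move 3 follows from the equivalence of (4.2) and (4.3).

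For (a) and (c), we claim that $c_j$ is $a^{K_j}$ times the twists around the groups of marked points lying between consecutive components of the boundary of $Y_j$. Put $\xi=a^f$ and $\chi=a^\sigma$. Then $t_0t_f=\Delta\xi^{-2}$, which commutes with $\xi$, and
$$c_0=\xi^{-4}\,({}^\Delta\chi)\,\Delta^2\,\chi^{-1}.$$
Two applications of (4.1) prove the claim for $j=0$. Each corner blow-up requires one more application, and the other blow-ups require none. Conditions (a) and (c) follow. ∎

**5.3. Proposition.** *Fix finitely many markings, connected by moves, one of which is as in Lemma 5.2. Stably, there are a subgroup $H\subset B(G_0)$, an element $t\in H$, and an action of $P$ on $H$ through conjugations in $B(G_0)$, with these properties.*

1. *Each of the markings is good, and its tuple is the suspension of its tuple of curves.*
2. *If an automorphism $\phi$ of $Y$ preserves each $D_i$ and carries one of the markings to another, then some automorphism of $H$ takes $t_L$ to $t_{\phi L}$ for all $L$.*

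**Proof:** Let $H$ be generated by the suspension of the tuple of curves of the marking in Lemma 5.2. Let $t$ be the entry in the position of $t_0$.

The braids which describe $X_f,X_\sigma,X_{K_1},\dots,X_{K_\ell}$ commute with one another. Indeed, $X_\sigma$ interchanges the two final pairs, $X_f$ acts in the same way on both, and the rest are nested full twists. Each of these braids changes the tuple of curves by an element of $\mathcal M$. By Theorem 4.1(1), it therefore changes the suspension by a conjugation in $B(G_0)$. This defines the action of $P$ on $H$.

Conditions (a) and (c) hold for these braids already in the free group, where $X_{K_0}$ is the full twist of four entries. The entry $x_j$ in the position of $s_j$ is fixed by $P_{j-1}$, and $t_{E_j}={}^{x_j}t$. It braids with $t$ by Theorem 4.1(2). So $x_j=s_j$, and the marking is good.

Now apply Lemma 5.1 to $H\times\mathcal M$. The required commutations hold by Lemma 5.2 and Theorem 4.1(3). The same braids act on both factors, which proves (1).

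In (2) the two markings have the same tuple of curves. So their tuples in $H$ are conjugate in $B(G_0)$. Both generate $H$, so we get an automorphism of $H$, and it fixes $t$. It intertwines $X_L$ with $X_{\phi L}$, because these act on the two tuples by the same braid. ∎

## 6. Two automorphisms

For an integer $k\ge2$, to be chosen below, let $Y$ be the surface of the seed
$$v_1=(1,1),\quad v_2=(-1,1),\quad v_3=(-1,0),\quad v_4=(0,-1),$$
$$v_5=(1,-1),\quad v_6=(-2,1),\quad v_7=(-1-k,\ k).$$
A relation $\sum a_iv_i=0$ determines a class in $P$ which is orthogonal to all components of $D$ and has degree $a_i$ on $E_{v_i}$. Order the vectors counterclockwise, and write $i\prec j$ for this order. The mixed area formula for toric intersection numbers gives
$$a\cdot a'=\sum_{i\prec j}a_ia'_j\,(v_i\wedge v_j)-\sum_ia_ia_i',\qquad a\cdot f_v=\sum_ia_i\max(0,v\wedge v_i).$$
Let $\Lambda\subset P$ be the lattice of relations among $v_1,\dots,v_6$. It has the basis
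$$e=(1,1,1,1,1,0),\quad e'=(1,0,0,1,1,1),\quad C=(0,1,0,0,1,0),\quad u=(0,-1,1,-1,0,0).$$
The nonzero products are
$$e\cdot e'=2,\qquad e'\cdot C=C\cdot u=1,\qquad C^2=-2,\qquad u^2=-4 .$$
So $\Lambda$ has signature $(1,3)$ and does not depend on $k$. Put $u'=e-2C-u=(1,0,0,2,-1,0)$, which is orthogonal to $e'$ and has square $-8$. Let $r_C(x)=x+(x\cdot C)C$, and let
$$U(e,u)(x)=x+(x\cdot e)u-(x\cdot u)e-\tfrac12u^2(x\cdot e)e$$
be the Eichler transformation.

**6.1. Lemma.** *There are automorphisms $\phi,\phi'$ of $Y$ which fix $D$ pointwise and act on $P$ as*
$$\phi=U(e,u)\,r_C,\qquad \phi'=U(e',u').$$
*If the fan is fine enough, each carries a given marking to one connected to it by moves.*

**Proof:** We use the maps of the Somos-5 and Somos-4 recurrences; compare [FM].

Mutate the seed $v_1,\dots,v_5$ at $v_3$ and apply $(x,y)\mapsto(y,-x)$. By (5.1) we recover the same seed. The seven rays through $v_1,\dots,v_5,(1,0),(0,1)$ are permuted cyclically. So we obtain an automorphism $\psi$ of the surface $S$ defined by this seed and this fan, and $\psi^7$ fixes its boundary pointwise. On relations, $\psi$ acts by
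$$(a_1,\dots,a_5)\mapsto(a_2,\ a_4,\ a_5,\ a_4+a_5-a_3,\ a_1).$$
It fixes $e$, interchanges $C$ with $e-C$, and sends $2u+C$ to $2u+C-e$. Hence $\psi^{-7}$ agrees with $U(e,u)r_C$ on the relations. Both maps fix the boundary classes. The relations and the boundary classes together span $e^\perp$ rationally, and an isometry which is trivial on $e^\perp$ is trivial. So the two maps agree on $\operatorname{Pic}(S)$.

The surface $Y$ is obtained from $S$ by blowing up points of the boundary. So $\psi^{-7}$ lifts to an automorphism $\phi$ of $Y$ which fixes the new exceptional classes. It is a composite of mutations and changes of lattice basis. This gives the assertion about markings, if we keep the blow-ups for $v_6$ and $v_7$ until last.

Similarly, mutate the seed $v_1,v_4,v_5,v_6$ at $v_4$ and apply $(x,y)\mapsto(y,-x-y)$. This recovers the seed, and cyclically permutes the previous seven rays together with $v_6$. The action on relations is
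$$(a_1,a_4,a_5,a_6)\mapsto(a_6,\ a_1,\ a_1+a_5-a_4,\ a_5).$$
It fixes $e'$ and sends $u'$ to $u'-e'$. The inverse of its eighth power gives $\phi'$. ∎

Put
$$E=f_{v_7}-E_{v_7},\qquad E^*=E+C .$$
For $a\in\Lambda$ we have $E\cdot a=(2k+1)a_1+a_2$. Hence $E\cdot C=1$, $E\cdot E^*=0$, and
$$E^*\cdot C=-1,\qquad E^*\cdot u=0,\qquad E^*\cdot e=E^*\cdot e'=2(k+1).\tag{6.1}$$

There is a marking whose last two exceptional classes are $E^*$ and $E$, with centres on the same boundary curve. To find it, mutate three times.

- After mutating at $v_7$, the class $E$ is exceptional, and $C$ is the relation among $-v_7$, $v_2$ and $v_7-v_2$.
- After mutating at $v_2$, the class $C$ is the relation between $-v_7$ and $v_7$.
- After mutating at this last vector $v_7$, the vector $-v_7$ occurs twice, with exceptional classes $E+C$ and $E$.

Move 1 then puts these two blow-ups last.

**6.2. Proposition.** *For a suitable $k$, the group $\Gamma=\langle\phi,\phi'\rangle$ satisfies condition (3) of Criterion 2.1.*

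**Proof:** The elements $\phi^2=U(e,2u+C)$ and $\phi'$ are unipotent and act trivially on $\Lambda^\perp$. Their unipotent lifts generate a subgroup $\Gamma_0$ of $\operatorname{Spin}(\Lambda)(\mathbb Q)$, which does not depend on $k$.

The real points of $\operatorname{Spin}(\Lambda)$ form $SL_2(\mathbb C)$, and the two generators have different fixed points on the sphere at infinity. So the real Zariski closure of $\Gamma_0$ is either a conjugate of $SL_2(\mathbb R)$ or the whole group. In the first case $\Gamma_0$ would fix a nonzero vector. That vector would be orthogonal to $e,\ 2u+C,\ e',\ u'$, which is impossible because these span $\Lambda\otimes\mathbb Q$. So $\Gamma_0$ is Zariski-dense.

We now use strong approximation [No, Theorem 5.4], [We]: a Zariski-dense subgroup of the integral points of a connected, simply connected semisimple group over $\mathbb Q$ has open closure in the finite adelic points. We may apply this to suitable powers of our unipotent generators. So the closure of $\Gamma_0$ contains a compact open subgroup $\prod_pK_p$. Let $U$ be the unipotent lift of $U(e,u)$. Then $U\in K_p$ for all $p$ outside a finite set $\Sigma$, which does not depend on $k$.

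Let $x$ be the projection of $E^*$ to $\Lambda\otimes\mathbb Q$. By (6.1), $x=x_0+(k+1)x_1$, where $x_0,x_1$ do not depend on $k$, and $x_0$ is nonzero and orthogonal to $e$ and $u$. Thus $Ux_0=x_0$.

The map $(g,y)\mapsto(y,gy)$, from $\operatorname{Spin}(\Lambda)\times\{y\ne0\}$ to the variety of pairs of vectors of equal norm, is a submersion. By the $p$-adic implicit function theorem, any two vectors of equal norm which are close enough to $x_0$ lie in one $K_p$-orbit. Choose $k+1$ divisible by a high power of each $p\in\Sigma$. For these $p$ there is then $g_p\in K_p$ with $g_pUx=x$. For the other primes take $g_p=U^{-1}$.

Since $\phi E=Ur_CE=UE^*$, the element $(g_p)$ of the closure of $\Gamma_0$ takes $\phi E$ to $E^*$. Approximating it by elements of $\Gamma_0$ gives (3). ∎

**6.3. Corollary.** *Stably, the suspension $(s,s^*)$ of two equal curves satisfies $[s,s^*]\in\operatorname{Res}B(G_0)$.*

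**Proof:** Apply Proposition 5.3 to a finite connected set of markings which includes one marking together with its images under $\phi$ and $\phi'$, and the marking ending with $E^*,E$. This gives condition (1) of the criterion. Condition (2) follows from (b) and (5.2) for the last of these markings. Condition (3) is Proposition 6.2. The elements $s(E)$ and $s(E^*)$ are the suspension of two copies of one curve $a_i$. ∎

## 7. Passage to hypersurfaces of degree $d$

We double once more, so that $s$ and $s^*$ act by braiding four critical values. This will make them accessible to Floer homology. Put
$$W=\{x^2+y^2+\zeta^4=1\}\subset\mathbb C^3 .$$

**7.1. Lemma.** *The choices above can be made so that there is a homomorphism $\Theta:B(G_0)\to B(G_0')$, for another ternary form $G_0'$, with the following properties. The elements $\Theta(s)$ and $\Theta(s^*)$ are represented by loops of polynomials for which:*

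1. *no critical value crosses the boundary of a certain disc $\mathbb D$, with $0\in\partial\mathbb D$;*
2. *the disc contains four critical values, which undergo the half twists about the two diagonals of a square;*
3. *near the four critical points, the base polynomial is, after rescaling and adding a constant, arbitrarily close to the function $\zeta+y_1^2$ on $W\times\mathbb C$.*

**Proof:** Let $(F,g)$ be the inserted pencil for $(s,s^*)$. By Theorem 4.1(4), we may shrink its tree before choosing $R$. The relevant critical values of $g|_Z$ are then $\pm\tau$, with $\tau$ as small as we like, and the others stay away from $0$. Near the two critical points, suitable coordinates give $g=w$ and $F\approx x^2+y^2+w^2-\tau^2$. Let $G=g+RF^2$. The loops $s,s^*$ are of the form $G-c$ with $|c|\le2\tau$.

For any polynomial $G_1$ with leading form $G_0$, the pair $(G_1,F)$ is a pencil for the weights $(1,1,1)$. Its member $G_1=0,\ F=\xi$ is smooth for large $\xi$, because it approaches $G_0=0,\ F_m=1$ after rescaling. Take a finite $2$-complex of polynomials $G_1$ which presents $B(G_0)$, and fix a large $\xi$. Insert the pairs $(G_1,F-\xi)$ with one general choice of higher terms. By Lemma 3.1, the inserted surfaces are smooth, and so are the inserted curves. Doubling now defines $\Theta$.

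It remains to follow the singular members of $(G-c,F)$. Put $\zeta=\sqrt R\,\xi$. The member at $\xi$ is the curve $F=\xi,\ g=c-\zeta^2$. The critical values of $g$ on $F=\xi$ are $O(1+|\xi|^2)$. So for large $R$ the singular members occur near
$$\zeta=\pm\sqrt{c-c_i},$$
where the $c_i$ are the critical values of $g|_Z$.

Four of these values, with $\zeta^2\approx c\mp\tau$, lie in the disc $|\zeta|\le3\sqrt\tau$. The others stay within $O(\tau)$ of fixed nonzero points. We can therefore slide the base value from infinity to the boundary of the disc, along a ray which avoids them for all $c$.

At $c=0$ the four values form a square. As $c\to\pm\tau$, the ends of one or the other diagonal collide. Finally, on $G=0$ we have $w=-\zeta^2$, so this surface is close to $W$ after rescaling. Lemmas 3.1 and 3.2 now give (1)–(3). ∎

**7.2. Lemma.** *For all but finitely many $(d,n)$ with $d\ge3$ and $n\ge2$, there is a polynomial $Q_0$ of degree $d$ in $n+1$ variables with the following properties. Its leading form has an isolated critical point. Its zero locus has exactly one singular point, where $Q_0$ is right equivalent to $G_0'+y_2^2+\dots+y_{n-1}^2$. The polynomials of degree less than $d$ unfold this singularity versally.*

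**Proof:** Let $d'=\deg G_0'$. We first find a polynomial of degree at most $d$ which has this singularity, possibly among others, and whose local Milnor algebra is spanned by polynomials of degree less than $d$.

If $d>3d'$, the displayed polynomial will do. If $n$ is large, introduce variables $z_\alpha,\lambda_\alpha$ for the monomials $x^\alpha$ in three variables with $2\le|\alpha|\le3d'$. For each $\alpha$ write $x^\alpha=x_ix^{\alpha'}$, and put $q_\alpha=z_\alpha-x_iz_{\alpha'}$, reading $z_{\alpha'}$ as $x^{\alpha'}$ if $|\alpha'|=1$. Let $\widehat G$ be the linear form obtained from $G_0'$ by replacing $x^\alpha$ with $z_\alpha$. The cubic
$$\widehat G+\sum\lambda_\alpha q_\alpha$$
equals $G_0'+\sum\lambda'_\alpha q_\alpha$ in triangular coordinates $(x,q,\lambda')$. Its Milnor algebra is spanned by affine-linear functions. Adding squares gives all larger $n$. Only finitely many pairs $(d,n)$ are left uncovered.

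Now homogenize to degree $d$. By versality, the nearby forms with a singular point of the same type form a manifold. Its tangent space at $Q$ consists of the forms vanishing on the Tjurina scheme of that point. This scheme imposes independent conditions in degree $d-1$, so its ideal sheaf is $d$-regular and is generated in degree $d$.

Suppose that every $Q$ in the manifold had a second singular point. On some open set we could choose such a point $p(Q)$ holomorphically. Differentiating $Q(p(Q))=0$ shows that all tangent vectors vanish at $p(Q)$, a contradiction. So some $Q$ has only one singular point.

Choose a general hyperplane at infinity. Since the singularity is weighted homogeneous, contact equivalence implies right equivalence. ∎

Any compact family of polynomials with leading form $G_0'$ can be rescaled to lie close to $G_0'$. By versality it is then realized, on a fixed ball and up to squares, by polynomials of degree $d$ near $Q_0$. These have no other critical values near $0$. Homogenizing, we obtain homomorphisms
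$$B(G_0)\xrightarrow{\ \Theta\ }B(G_0')\longrightarrow\widetilde\Phi_{d,n}.\tag{7.1}$$
The images of $s$ and $s^*$ have the properties listed in Lemma 7.1, with the local model
$$\zeta+y_1^2+\dots+y_{n-1}^2\quad\text{on}\quad W\times\mathbb C^{n-1}.\tag{7.2}$$

## 8. Floer homology

We use Floer homology of exact Lagrangians with complex coefficients, and the Picard–Lefschetz theory of [Se1]. Let $Q$ be the base polynomial of degree $d$, and let $X=Q^{-1}(0)$. An embedded arc $\gamma\subset\mathbb D$ from $0$ to a critical value determines a Lagrangian sphere $V_\gamma\subset X$. A word $h$ in $s,s^*$ determines a braid $\bar h$ of the four critical values.

A loop which is trivial in $\widetilde\Phi$ may still act nontrivially on the affine variety $X$, because a null-homotopy can move the hyperplane at infinity. The next lemma deals with this.

**8.1. Lemma.** *If $h$ is trivial in $\widetilde\Phi$, then for every arc $\gamma$ and every Lagrangian sphere $V\subset X$,*
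$$\dim HF(V,V_{\bar h\gamma})=\dim HF(V,V_\gamma).$$

**Proof:** Let $\widehat Q=x_0^dQ(x/x_0)$ and $M=\{\widehat Q=1\}\subset\mathbb C^{n+2}$. These Milnor fibres form a locally trivial family of Liouville manifolds over all of $\widetilde U$. Perturbing $Q$ if necessary, we may assume that $x_0:M\to\mathbb C$ is a Lefschetz fibration. Its fibre over $x_0\ne0$ is $Q^{-1}(x_0^{-d})$.

Choose a slit from $0$ to $\infty$ in the plane of values of $Q$, which meets $\mathbb D$ only at $0$ and contains no critical value. Its preimage in the $x_0$-plane consists of $d$ rays. They divide the plane into $d$ sectors, each containing one copy of $\mathbb D\setminus\{0\}$.

Lift $\gamma$ to two adjacent sectors, and join the two lifts by a circular arc near $x_0=\infty$. The two vanishing cycles along this path agree. So it is a matching path, and it defines a Lagrangian sphere $S_\gamma\subset M$. The construction can be followed continuously along the loop $h$, and it ends at $S_{\bar h\gamma}$. If $h$ is null-homotopic in $\widetilde U$, the two spheres are therefore Lagrangian isotopic in $M$. Being simply connected, they are Hamiltonian isotopic.

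The two rays bounding the first sector form a properly embedded line, once the corner at the origin is smoothed. Transport $V$ along this line to get an exact Lagrangian $L\cong V\times\mathbb R$ in $M$. Each of our matching paths crosses the line exactly once, and together with the line it bounds no region of the plane. By the open mapping theorem, all Floer strips lie in the fibre over the crossing point. Hence
$$HF(L,S_\gamma)\cong HF(V,V_\gamma),$$
and likewise for $\bar h\gamma$. Invariance under compactly supported Hamiltonian isotopy finishes the proof. ∎

**8.2. Lemma.** *If $\bar h\ne1$, there are arcs $\beta,\gamma$ for which $\dim HF(V_\beta,V_{\bar h^k\gamma})$ is unbounded as $k\to\infty$.*

**Proof:** The coordinates of the model (7.2) are holomorphic functions on a ball in $\mathbb C^{n+1}$. Approximating them by polynomials gives an exact Kähler form on $\mathbb C^{n+1}$ which is close to that of the model on a region containing the thimbles. This region may be taken to be a component of a sublevel set of the potential. Floer homology is invariant under deformation of the form and of the fibration, and by the maximum principle it can be computed inside the region. So we may work in the model.

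For $n=2$, the fibre over the base value $\zeta_0$ is the $A_7$ Milnor fibre
$$x^2+y^2+(\zeta_0-y_1^2)^4=1 .$$
The sphere $V_\gamma$ is the matching sphere over the preimage $\tilde\gamma$ of $\gamma$ in the $y_1$-plane. By Khovanov and Seidel [KS], the dimension of $HF(V_\beta,V_\gamma)$ is twice the geometric intersection number of $\tilde\beta$ and $\tilde\gamma$, a common endpoint counting one half. (For complex coefficients, combine their algebraic computation with the formality theorem of [ST].)

The lifts of a distinguished system of four arcs fill the disc with eight marked points. The lift of $\bar h$ has infinite order modulo the centre of the braid group on eight strands. So the intersection numbers are unbounded for some $\beta,\gamma$ in the system.

Adding a square cannot decrease these dimensions. Indeed, let $\mathcal B$ be the Fukaya algebra of a distinguished basis of vanishing cycles, and let $\mathcal A$ be its directed subalgebra. By [Se2, Theorem 6.4 and §4], adding a square leaves $\mathcal A$ unchanged. It replaces the $\mathcal A$-bimodule $\mathcal B$ by $\mathcal A\oplus(\mathcal B/\mathcal A)[-1]$. Each $V_\gamma$ is represented by a twisted complex over $\mathcal A$, obtained by mutations, and this complex is the same before and after [Se1, §17]. Evaluating the sequence $0\to\mathcal A\to\mathcal B\to\mathcal B/\mathcal A\to0$ on two such complexes gives the inequality. ∎

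**Proof of Theorem 1.2:** The half twists about the two diagonals of a square generate a free group. Indeed, the usual homomorphism from the four-strand braid group to $SL_2(\mathbb Z)$ takes them to transvections along vectors with intersection number two. So $\bar h\neq1$ for every nontrivial reduced word $h$ in $s,s^*$. By Lemmas 8.1 and 8.2, applied to the powers of $h$, the image of $h$ in $\widetilde\Phi$ is nontrivial. Thus the images of $s$ and $s^*$ generate a free group.

The commutator subgroup of this free group injects into $\Phi$. For the kernel of $\widetilde\Phi\to\Phi$ is generated by the loop of scalars, along which the discriminant has nonzero winding number, whereas this winding number vanishes on commutators.

By Corollary 6.3 and (7.1), the image of this commutator subgroup lies in $\operatorname{Res}(\Phi)$. It is free of infinite rank, and the theorem follows. ∎

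## 9. Remarks and open questions

**(A) Singularities.** Suppose that an isolated hypersurface singularity in at least three variables deforms to $G_0'$ plus a sum of squares. This holds whenever its multiplicity is large enough. Then the fundamental group of the discriminant complement in its versal unfolding also has a free group in its finite residual. Lemma 8.2 suffices here, since the loops act on the Milnor fibre itself.

**(B) The remaining cases.** Three variables are essential to our construction, because relation (4.3) is obtained only after suspension. We do not know whether $\Phi_{d,1}$ is linear or residually finite for large $d$. The use of polynomial approximation also leaves the finite exceptional set of Theorem 1.2 undetermined. In particular we cannot decide the case of quartic surfaces or of cubic threefolds.

**(C) Questions.** Theorem 1.1 gives largeness, whereas Theorem 1.2 gives a free subgroup. Is $\operatorname{Res}(\Phi_{d,n})$ itself large? A representation which showed this could not extend to $\Phi_{d,n}$. One would also like to know whether the quotient $\Phi_{d,n}/\operatorname{Res}(\Phi_{d,n})$ is linear, and how much of it is seen by the cyclic covers of [CT].

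## References

[ACT] D. Allcock, J. Carlson and D. Toledo, A complex hyperbolic structure for moduli of cubic surfaces, C. R. Acad. Sci. Paris 326 (1998), 49–54.

[CT] J. Carlson and D. Toledo, Discriminant complements and kernels of monodromy representations, Duke Math. J. 97 (1999), 621–648.

[FM] A. Fordy and R. Marsh, Cluster mutation-periodic quivers and associated Laurent sequences, J. Algebraic Combin. 34 (2011), 19–66.

[GHK] M. Gross, P. Hacking and S. Keel, Birational geometry of cluster algebras, Algebr. Geom. 2 (2015), 137–175.

[Ha] R. Hain, Mapping class groups of simply connected Kähler manifolds, arXiv:2304.01410.

[Har] R. Harris, The kernel of the monodromy of the universal family of degree $d$ smooth plane curves, arXiv:1904.10355.

[HK1] P. Hacking and A. Keating, Homological mirror symmetry for log Calabi–Yau surfaces, with an appendix by W. Lutz, arXiv:2005.05010.

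[HK2] P. Hacking and A. Keating, Symplectomorphisms of some Weinstein 4-manifolds, arXiv:2112.06797.

[KS] M. Khovanov and P. Seidel, Quivers, Floer cohomology, and braid group actions, J. Amer. Math. Soc. 15 (2002), 203–271.

[Ku] Y. Kuno, The mapping class group and the Meyer function for plane curves, Math. Ann. 342 (2008), 923–949.

[Lö] M. Lönne, Fundamental groups of projective discriminant complements, Duke Math. J. 150 (2009), 357–405.

[LP] C. Labruère and L. Paris, Presentations for the punctured mapping class groups in terms of Artin groups, Algebr. Geom. Topol. 1 (2001), 73–114.

[No] M. Nori, On subgroups of $GL_n(\mathbb F_p)$, Invent. Math. 88 (1987), 257–275.

[Ru] L. Rudolph, Algebraic functions and closed braids, Topology 22 (1983), 191–202.

[Sa] N. Salter, Topological monodromy kernels for fundamental groups of discriminant complements, arXiv:2410.05195.

[Se1] P. Seidel, Fukaya Categories and Picard–Lefschetz Theory, European Mathematical Society, 2008.

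[Se2] P. Seidel, Suspending Lefschetz fibrations, with an application to local mirror symmetry, Comm. Math. Phys. 297 (2010), 515–528.

[ST] P. Seidel and R. Thomas, Braid group actions on derived categories of coherent sheaves, Duke Math. J. 108 (2001), 37–108.

[To] D. Toledo, Projective varieties with non-residually finite fundamental group, Publ. Math. IHÉS 77 (1993), 103–119.

[We] B. Weisfeiler, Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups, Ann. of Math. 120 (1984), 271–315.
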